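\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\eul}{\operatorname{eul}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sig}{\operatorname{sig}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\BSO}{B\mathrm{SO}}
\newcommand{\BSPL}{B\mathrm{SPL}}
\newcommand{\BSTop}{B\mathrm{STop}}

\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cG}{{\mathcal G}}
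\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fo}{{\mathfrak o}}

\begin{document}

\title{Pontryagin classes of piecewise linear $\R^4$-bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Pontryagin classes of an oriented vector bundle of rank~$4$ satisfy
$p_2=e^2$ and $p_i=0$ for $i>2$. Using $\SU(3)$ instantons on families of
piecewise linear $4$-spheres, we prove that each of these relations holds
for all piecewise linear $\R^4$-bundles, rationally and modulo almost every
prime. No such theorem holds in any higher dimension. We deduce that
$\Top(4)/\PL(4)$ has an infinite homotopy group, that the Pontryagin-Weiss
classes vanish on the diffeomorphism group of the $4$-disk, and that in
every dimension $4j-1\geq 7$ there are exotic spheres of odd order which do
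not arise from this group.
\end{abstract}

\maketitle

\section*{Introduction}

A fiber bundle with fiber $\R^n$ is called a Euclidean bundle. Its structure
group may be the group $\Top(n)$ of homeomorphisms of $\R^n$, or the
piecewise linear group $\PL(n)$. An oriented Euclidean bundle has an Euler
class $e$, and it has Pontryagin classes $p_i$, each defined rationally and
modulo almost every prime. For vector bundles these satisfy
\begin{equation*}
p_i=e^2\ \text{ if }2i=n,\qquad p_i=0\ \text{ if }2i>n\ .\tag{$*$}
\end{equation*}

To ask whether ($*$) holds for Euclidean bundles (see~\cite{R-W}) is to ask
for a cohomological form of the Smale Conjecture, since by Morlet's theorem
$\Diff(S^n)/\Or(n+1)$ is the $(n+1)$-fold loop space of $\PL(n)/\Or(n)$. For
$n\leq 3$, the theorems of Smale and Hatcher~\cite{Hat} show that $\Or(n)$,
$\PL(n)$, and $\Top(n)$ are homotopy equivalent, so ($*$) holds. Indeed, the
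diffeomorphism group of every elliptic $3$-manifold has the homotopy type of
its isometry group. This was checked on path components by
McCullough~\cite{M}, and completed in~\cite{HKMR,BK1,BK2}. For large $n$,
Weiss~\cite{W2} discovered that ($*$) fails. It is now known to fail
rationally for every $n\geq6$ \cite{G-RW}, even for bundles over
spheres~\cite{K-K}, and this produces infinitely many rational homotopy
classes in $\Diff(S^n)$ that do not come from isometries. Galatius and
Randal-Williams~\cite{G-RW} also showed that ($*$) fails modulo all large
primes for $\Top(4)$ and $\Top(5)$, and hence for $\PL(5)$.

This leaves $\PL(4)$, the group that governs $\Diff(S^4)$. The Smale
Conjecture is false for $S^4$, by Watanabe's calculation of configuration
space integrals~\cite{Wat}, so $\PL(4)$ is not rationally equivalent to
$\Or(4)$. Watanabe's classes have counterparts in higher dimensions, and Lin
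and Xie~\cite{L-X} showed that they survive in $\Top(4)$. One might
therefore expect Weiss's classes to be present as well. We prove that they
are not: the relations ($*$) hold for $\PL(4)$. This is
theorem~\ref{thm:main}, whose proof takes up most of the paper. The resulting
picture is shown in table~\ref{tab:relations}.

The proof uses gauge theory on the fibers of a PL bundle of $4$-spheres. For
a single manifold with a measurable conformal structure, that theory is due
to Donaldson and Sullivan~\cite{D-S}, and our basic estimate is theirs. The
signature operator in this setting is due to Teleman~\cite{T} (see
also~\cite{C-S-T}), and was studied in families by Hilsum~\cite{Hil}. We use
instantons of charge~$1$, as did Donaldson~\cite{D} and, for smooth families,
Baraglia~\cite{Bar}. The new step is to regard the $\SU(2)$ instantons as the
reducible $\SU(3)$ instantons. Their normal bundle is then an index bundle of
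rank~$0$, whose Chern character records half of the Hirzebruch class of the
sphere bundle. Because the link of the reducibles is a boundary, the Chern
classes of this index bundle integrate to zero, and this forces~($*$). The
device of placing one moduli space among the reducibles of a larger one
comes from Pidstrigach and Tyurin~\cite{P-T}.

We then give two applications. In every dimension $n\neq4$, the space
$\Top(n)/\PL(n)$ is contractible or a $K(\Z/2,3)$. We show that
$\Top(4)/\PL(4)$ is nontrivial at almost every prime, and has an infinite
homotopy group in some degree at most~$7$. We also show that an exotic
$(4j-1)$-sphere constructed from a family of diffeomorphisms of $D^4$ has
order divisible by no prime greater than $2j+1$. Our methods do not decide
whether ($*$) holds with rational coefficients for $\Top(4)$.

\begin{table}
\begin{small}
\renewcommand{\arraystretch}{1.5}
\setlength{\tabcolsep}{2 ex}
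\setlength{\fboxsep}{0pt}
\fbox{%
\begin{tabular}{l|l|l}
$n$&$\PL(n)$&$\Top(n)$\\
\hline
\hline
$n\leq3$&hold&hold\\
\hline
$n=4$&hold (theorem~\ref{thm:main})&fail modulo $\ell$\\
\hline
$n=5$&fail modulo $\ell$&fail modulo $\ell$\\
\hline
$n\geq6$&fail, also rationally&fail, also rationally
\end{tabular}}
\end{small}
\bigskip
\caption{The relations ($*$) for Euclidean bundles ($\ell$ a large prime)}
\label{tab:relations}
\end{table}

\section{Pontryagin classes}
\label{sec:classes}

Let $\BSPL(n)$ be the classifying space for oriented PL microbundles of rank
$n$, or equivalently~\cite{K-L} for oriented PL $\R^n$-bundles. Fix an
integer $j\geq2$. We use \v Cech cohomology with coefficients in a field
$\Bbbk$, which is either $\Q$ or $\F_\ell$ for a large prime $\ell$. Here
\emph{large} means greater than a bound that depends only on $j$, and which
we will raise finitely many times. Since $\PL/\Or$ has finite homotopy
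groups~\cite{H-M,K-M}, $H^*(\BSPL)$ agrees with $\Bbbk[p_1,p_2,\dots]$ through
degree $4j$. The Chern character and the other power series below have only
finitely many denominators in a bounded range of degrees. Formulas involving
them are asserted through degree $4j$ on the base of a bundle, and through
the corresponding degree on its total space.

\begin{theorem}
In $H^*(\BSPL(4);\Bbbk)$ we have $p_2=e^2$, and $p_i=0$ for $2<i\leq j$. In
particular, the rational Pontryagin classes of every oriented PL
$\R^4$-bundle satisfy $p_2=e^2$ and $p_i=0$ for all $i>2$.
\label{thm:main}
\end{theorem}

The rest of this section is the proof. After some preliminaries, we establish
the index formulas that we need in sections~\ref{sec:signature}
and~\ref{sec:half}. Section~\ref{sec:instantons} gives the compactness
theorem for instantons, and section~\ref{sec:model} cuts the moduli space out
of a finite-dimensional manifold. The main step is the study of the reducible
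instantons in section~\ref{sec:reducibles}. The theorem then follows from a
short calculation in section~\ref{sec:calculation}.

\subsection{Sphere bundles and Fredholm families}
\label{sec:preliminaries}

Let $\xi$ be an oriented PL microbundle of rank $4$ over a finite polyhedron
$B$. By~\cite{K-L}, $\xi$ is the germ along a section $z$ of an oriented PL
$S^4$-bundle $\pi\colon E\to B$. Let $\omega\in H^4(E)$ be the Thom class of
$\xi$ minus $\pi^*e$. Then $1$ and $\omega$ form a basis of $H^*(E)$ over
$H^*(B)$, and
\begin{equation}
z^*\omega=0,\qquad\pi_*\omega=1,\qquad\omega^2=-e\,\omega\ .
\label{eq:omega}
\end{equation}

Identify the model fiber with the round sphere by radial projection. A
\emph{chart} is a local trivialization of $E$ in which $z$ is constant. We
call a continuous family of homeomorphisms $h_b$ \emph{admissible} if the
$h_b$ are locally uniformly bi-Lipschitz and $dh_b$ is continuous in measure
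as a function of $b$. A fiber-preserving piecewise differentiable
homeomorphism is admissible. For it is smooth and nondegenerate on each
simplex of a triangulation, and if $(b_0,x)$ lies in an open simplex that
meets its fiber in an open set, then $dh_b(x)\to dh_{b_0}(x)$ as $b\to b_0$.
In particular, the changes of chart are admissible.

A \emph{metric} on $E$ is a family of measurable Riemannian metrics $g_b$ on
the fibers which, in charts, is continuous in measure and uniformly
comparable to a smooth metric. We obtain one by patching the round metrics of
finitely many charts with a partition of unity on $B$. We may arrange that
over a prescribed point $b_0$ it is the round metric of a chart.

Pullback by an admissible family commutes with $d$. On $L^p$ forms with
$p<\infty$ it is strongly continuous, being uniformly bounded, and continuous
on continuous forms by dominated convergence. It need not be norm continuous,
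so we adopt the following conventions for Banach bundles over a compact
metric space $Y$. Transition maps, and all \emph{families} of bounded
operators, are strongly continuous. A family is \emph{compact} if it carries
the unit ball bundle into a compact subset of the total space. The compact
families form an ideal. A family is \emph{Fredholm} if it is invertible
modulo this ideal. The next lemma is a standard fact about collectively
compact operators~\cite{Ans}.

\begin{lemma}
If $T$ is a Fredholm family and $T_{y_0}$ is invertible, then for $y$ near
$y_0$ the $T_y$ have uniformly bounded and strongly continuous inverses.
\label{lem:inverse}
\end{lemma}

\begin{proof}
Work in a local trivialization. After adding a constant compact operator to a
parametrix $R$, we have $RT=1+K$ with $K$ compact and $K_{y_0}=0$. If $y_n\to
y_0$, $\|v_n\|=1$, and $(1+K_{y_n})v_n\to0$, then a subsequence of the $v_n$
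converges to a unit vector in the kernel of $1+K_{y_0}$, which is absurd. So
$1+K_y$ is uniformly bounded below near $y_0$, and is invertible by the
Fredholm alternative. The same holds for $TR$. Uniformly bounded inverses of
a strongly continuous family are strongly continuous.
\end{proof}

This is all that the usual construction of the index bundle requires. If
$T_{y_0}$ is surjective, we can make it invertible by adjoining finitely many
linear functionals, so the nearby $T_y$ are surjective and their kernels form
a vector bundle. In general, we add to $T$ a map $\sigma$ defined on a trivial
bundle of rank $r$ so that $T+\sigma$ is surjective, and put $\ind
T=[\ker(T+\sigma)]-r$. This class in $K(Y)$ (or $KO(Y)$ for real operators)
is natural, homotopy invariant, additive under sums and compositions, and
unchanged by compact perturbations.

We will also need to change function spaces. Suppose that $T$ extends to a
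Fredholm family, with the same numerical index, on larger Banach bundles in
which the given ones are dense. Then $T+\sigma$ remains surjective, so its
kernel cannot grow, and the index bundle is unchanged.

\subsection{The signature operator}
\label{sec:signature}

For the moment, let the fiber of $E$ be any closed oriented smooth manifold
of even dimension, with admissible changes of chart. On the $L^2$ forms of
each fiber we have Teleman's self-adjoint operator $D=d+d^*$, which
anticommutes with the signature grading $\gamma$ determined by $g_b$
\cite{T}.

In a chart, $d$ is the ordinary exterior derivative and does not depend on
$b$. It has closed range, finite-dimensional cohomology, and a compact right
inverse on its range. The $g_b$-orthogonal projections to the fixed subspaces
$\operatorname{im}d$ and $\ker d$ are strongly continuous in $b$. Hence the
partial inverse of $D$ and the projection to $\ker D$ are compact families,
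and so are the resolvents of $D$. Put $\Phi=D(1+D^2)^{-1/2}$. If $f\in C(E)$
has a fiberwise derivative that is bounded and continuous in measure, then
$[D,f]$ is a bounded family, and the resolvent integral for $\Phi$
\cite{B-J} shows that $[\Phi,f]$ is compact. By density this holds for all
$f\in C(E)$. Thus $\Phi$ defines a Kasparov $(C(E),C(B))$-module.

If a complex vector bundle $\E$ on $E$ is the image of a projection
$\Pi\colon E\to M_N(\C)$, we put
$$\sig_E(\E)=\ind(\Pi\Phi_+\Pi)\in K(B)\ ,$$
where $\Phi_+$ is the restriction of $\Phi$ to the $+1$ eigenspace of
$\gamma$. By homotopy invariance this does not depend on the metric. The
following is a case of the index theorem for Lipschitz families
(compare~\cite{Hil}). We include a proof, since we need it modulo $\ell$.
Write $\widehat L=\sum4^{-i}L_i$, where the $L_i$ are the Hirzebruch classes.

\begin{proposition}
For the $S^4$-bundle $E$ associated to $\xi$, we have
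$$\ch\sig_E(\E)=4\,\widehat L(\xi)\,\pi_*\ch\E\ .$$
\label{prop:signature}
\end{proposition}

\begin{proof}
We first note two standard properties of $\sig$. The first is locality.
Suppose that $E$ and $E'$ share an open set $U$, by an admissible
identification preserving fibers and orientations. A class in $K_c(U)$ has
the form $[\Pi]-[\Pi_0]$, where $\Pi_0$ is constant and $\Pi-\Pi_0$ has
compact support in $U$. Choose a cutoff function $f$ with compact support in
$U$, equal to $1$ on the support of $\Pi-\Pi_0$, and choose metrics that agree
near the support of $f$. Then $fD-D'f$ is bounded, so $f\Phi-\Phi'f$ is
compact. The unitary operator
$$\begin{pmatrix}\sqrt{1-f^2}&-f\\ f&\sqrt{1-f^2}\end{pmatrix}$$
commutes with $\Phi\oplus\Phi'$ modulo compact families, and conjugates
$\Pi\oplus\Pi_0$ to $\Pi_0\oplus\Pi$. So $\sig_E$ and $\sig_{E'}$ agree on
$K_c(U)$.

The second is multiplicativity. For a product metric, the Kasparov module of
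$E\times S^2$ is the exterior product of those of $E$ and $S^2$ \cite{B-J}.
So if $\beta_0$ is the suitably signed Bott class of $S^2$, then
$\sig_{E\times S^2}(v\times\beta_0)=2\sig_E(v)$.

Now $E-z(B)\to B$ is a homotopy equivalence, so each class in $K(E)$ is the
sum of a class from $B$ and a class $v$ that can be supported in any
neighborhood of $z(B)$. Both sides of the formula vanish on classes from $B$.
To treat $v$, we may pull back along any map that is injective on cohomology
through degree $4j$. Since $\PL/\Or$ has finite homotopy groups, we may
therefore assume that $\dim B\leq4j$ and that $\xi$ is stably a vector
bundle. By~\cite{H-W}, $\xi\oplus\R^{2r}$ is then piecewise differentiably
isomorphic to a vector bundle $\xi'$, for an $r$ depending only on $j$. By
our two properties, $2^r\sig_E(v)$ is the value of $\sig$ on
$v\times\beta_0^r$, computed in the linear sphere bundle $S(\xi'\oplus\R)$.
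The Atiyah-Singer theorem for families~\cite{A-S} evaluates this in
$K$-theory, and its Chern character is $2^{r+2}\,\widehat L(\xi')\,\pi_*\ch v$.
The denominators that occur in passing to cohomology depend only on $j$ and
$r$.
\end{proof}

\subsection{The half-signature operators}
\label{sec:half}

We return to the $S^4$-bundle $E$. Let $P^\pm$ be the projections to the
self-dual and anti-self-dual $2$-forms $\Lambda^\pm_b$ of $g_b$, and let $Z^p$
be the bundle of exact $L^p$ $2$-forms. Following~\cite{D-S}, we claim that
for all $p\geq2$ sufficiently near $2$,
\begin{equation}
P^\pm\colon Z^p\longrightarrow L^p\Lambda^\pm_b\quad\text{are isomorphisms of
Banach bundles.}
\label{eq:DS}
\end{equation}
In a chart, write $\eta=\eta^++\eta^-$ for the splitting given by the round
metric. The condition $P^+\eta=0$ reads $\eta^+=\mu_b\eta^-$, where $\mu_b$ is
continuous in measure and $|\mu_b|\leq\kappa<1$. On exact forms, $\eta^+$ is
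arbitrary and $\eta^-=S_0\eta^+$ for a singular integral operator $S_0$. This
is an isometry in $L^2$, since $\int\eta\wedge\eta=0$. By interpolation,
$\kappa\|S_0\|_p<1$ for $p$ near $2$, so $1-\mu_bS_0$ is inverted by its
Neumann series. The same argument applies to $P^-$.

Fix such a $p$ with $2<p<4$, and put $q=2p$. The inclusions $W^{1,p}\subset
L^q$ and $W^{1,q}\subset C^0$ are compact. The spaces
$$\Omega^0=W^{1,q},\qquad\Omega^1=\{a\in L^q\Lambda^1\mid da\in L^p\},\qquad
\Omega^\pm=L^p\Lambda_b^\pm$$
do not depend on the chart, and form Banach bundles over $B$. Let
$\Omega^0_z\subset\Omega^0$ consist of the functions vanishing at $z$.

In each chart take the round operator $\Delta^{-1}d^*$, normalized by a
constant to have values in $\Omega^0_z$, and patch these by a partition of
unity on $B$. This gives a family $\delta\colon L^q\Lambda^1\to\Omega^0_z$ with
$\delta\,df=f-f(z)$, so $(\delta,d)\colon\Omega^1\to\Omega^0_z\oplus Z^p$ is an
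isomorphism. In a chart, each $a\in\Omega^1$ is an exact form plus a form of
class $W^{1,p}$. Since $1-d\delta$ kills exact forms,
\begin{equation}
1-d\delta\colon\Omega^1\longrightarrow L^q\Lambda^1\quad\text{is a compact
family.}
\label{eq:compact}
\end{equation}

Let $Y$ be a compact metric space with a map to $B$. By approximation, any
vector bundle $\E$ on $Y\times_BE$ is the image of a projection $\Pi$ whose
entries are continuous sections of $\Omega^0$. A \emph{connection} on $\E$ is
an operator $d_A=\Pi d+a$, where the entries of $a=\Pi a\Pi$ are continuous
sections of $\Omega^1$. Define
$$D_A^\pm=(\Pi\delta,\,P^\pm d_A)\colon\ \Omega^1(\E)\longrightarrow
\Omega^0(\E)\oplus\Omega^\pm(\E)\ .$$

\emph{From now on we assume that $E$ carries an $\SU(2)$-bundle $V$,
trivialized along $z$, which has $c_2=1$ on each fiber.} Thus $c_2(V)=\omega$.
We will see in section~\ref{sec:calculation} that this assumption is harmless.

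\begin{proposition}
The families $D_A^\pm$ are Fredholm. There are classes $x^\pm\in H^{\rm
even}(B)$, natural under pullback and with constant terms $\mp2$, such that
for all $Y$, $\E$, and $A$,
\begin{equation}
\ch\ind D_A^\pm=-z^*\ch\E+x^\pm\,\pi_*\ch\E\ .
\label{eq:index}
\end{equation}
Moreover, $x^--x^+=4\,\widehat L(\xi)$.
\label{prop:half}
\end{proposition}

\begin{proof}
Give the complement of $\E$ in $\C^N$ a connection $A'$, and write
$d_A\oplus d_{A'}=d+\alpha$, with $\alpha$ of class $\Omega^1$. The commutator
$[\delta,\Pi]\colon L^q\to W^{1,q}$ is a compact family. Indeed, for the
operator coming from one chart, it is compact when $\Pi$ is replaced by a
smooth matrix, and it is norm continuous in $\Pi\in W^{1,q}$. Using
(\ref{eq:compact}), we see that modulo compact families
$$D_A^\pm\oplus D_{A'}^\pm=
\begin{pmatrix}1&0\\ P^\pm(\alpha\wedge d\,\cdot\,)&1\end{pmatrix}
\begin{pmatrix}\delta\\ P^\pm d\end{pmatrix}\ .$$
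By (\ref{eq:DS}) this is Fredholm, so both summands are. When $\E$ is the
trivial line bundle, the index is $-1$.

Deforming to the round metric and a smooth connection shows that the
numerical index is that of $d_A^*\oplus d_A^\pm$ on $S^4$, which is $\pm2c_2(\E)-
\operatorname{rank}\E$ \cite{A-H-S}. By homotopy invariance and the remark at
the end of section~\ref{sec:preliminaries}, $\ind D_A^\pm$ is independent of
$A$, $\Pi$, $\delta$, the metric, and $p$. So it defines a natural
$K(Y)$-linear map $K(Y\times_BE)\to K(Y)$. The source is free on $1$ and
$V-2$. Since $z^*\ch(V-2)=0$ and $\pi_*\ch(V-2)$ is invertible,
(\ref{eq:index}) holds for a unique $x^\pm$, determined by the case $Y=B$ and
$\E=V$. The numerical index gives its constant term.

For the last assertion take $Y=B$. By proposition~\ref{prop:signature}, it
suffices to show that $\ind D_A^--\ind D_A^+=\sig_E(\E)$. Let
$S=P^-(P^+)^{-1}$ be the isomorphism from $L^r\Lambda_b^+$ to $L^r\Lambda_b^-$
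given by (\ref{eq:DS}), where $r=2$ or $r=p$. In a chart, write $\eta\in Z^r$
as $da$ with $a$ coexact. For smooth $f$, the form $f\eta$ differs from the
exact form $d(fa)$ by $df\wedge a$, which is a compact function of $\eta$. So
$S$ commutes with continuous functions modulo compact families, and $\Pi S\Pi$
is Fredholm. Its numerical index can be computed with the round metric, so
its index bundle is the same for $r=2$ and $r=p$. For $a\in\Omega^1(\E)$,
$$P^-d_Aa-\Pi SP^+d_Aa=\Pi\,(P^--SP^+)(\alpha\wedge a)\ ,$$
and by (\ref{eq:compact}) the right side is a bounded function of $\Pi\delta a$
plus a compact term. So modulo compact families, $D_A^-$ is $D_A^+$ followed
by a triangular matrix with diagonal entries $1$ and $\Pi S\Pi$. Therefore
$\ind D_A^--\ind D_A^+=\ind(\Pi S\Pi)$.

Finally, let $\cH=L^2\Lambda^0\oplus L^2\Lambda^1\oplus Z^2$. It is invariant
under $\Phi$, and since $H^2(S^4)=0$ its orthogonal complement is
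$\gamma\cH$. So $J_\pm=(1\pm\gamma)/\sqrt2$ map $\cH$ unitarily onto the
eigenspaces of $\gamma$, and
$$\Phi_+=(J_-J_+^{-1})\,(J_+\Phi J_+^{-1})\ .$$
The first factor is the direct sum of $S$ and a pointwise bundle isomorphism.
Hence the second factor also commutes with functions modulo compact
families. It is self-adjoint, so its compression by $\Pi$ has index $0$ (add
$is$ for $0\leq s\leq1$). Therefore $\sig_E(\E)=\ind(\Pi S\Pi)$.
\end{proof}

\subsection{Instantons}
\label{sec:instantons}

Put $G=\SU(3)$, with Lie algebra $\fg$. Let $\cA\to B$ be the bundle of
$G$-connections of class $\Omega^1$ on the fibers of $V\oplus\C$. Let $\cG$ be
the bundle of gauge groups of class $\Omega^0$, and $\cG_0$ the subgroups of
transformations that are the identity at $z$. Then $G$ acts on
$\cB=\cA/\cG_0$. An \emph{instanton} is a connection with $P^+F_A=0$, and
$\cM\subset\cB$ denotes the set of instantons. In a small chart, orthogonal
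projection to a nearby smooth quaternionic line bundle identifies the $V_b$
with a fixed smooth bundle, by isomorphisms that are continuous in $W^{1,q}$.
This makes $\cA$, $\cG$, and $\cB$ locally products.

The gauge action is smooth and proper, and the usual proof of the slice
theorem (section~4.2 of~\cite{D-K}) applies. Indeed, for the round metric of a
chart, $d_A^*d_A\colon W^{1,q}\to W^{-1,q}$ is a compact perturbation of the
Laplacian. So near the orbit of $A$, a fiber of $\cB$ is modeled on
$$G\times_{\Gamma_A}\{a\in\Omega^1\mid d_A^*a=0,\ \|a\|<\epsilon\}\ ,$$
where $\Gamma_A$ is the stabilizer. On this slice $da$ and $d^*a$ lie in $L^p$,
so the norm is equivalent to the $W^{1,p}$ norm. The Coulomb condition is
symmetric in the two connections, so by applying it to $A$ and a nearby
smooth connection we see that every $A$ is gauge equivalent to a connection
of class $W^{1,p}$.

If the stabilizer of an instanton is larger than the center of $G$, then the
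instanton splits off a line bundle. This line bundle is flat, by
(\ref{eq:DS}). Since $c_2=1$, the complementary $\SU(2)$ instanton does not
split further. We call such an instanton \emph{reducible}. Its stabilizer is
conjugate to the circle
$$\Gamma=\{\operatorname{diag}(\lambda,\lambda,\lambda^{-2})\mid|\lambda|=1\}\ .$$

Let $\cP\to B$ be the bundle of probability measures on the fibers of $E$. It
is compact, and contains $E$ as the set of point masses. Define a continuous
$G$-invariant map $m\colon\cB\to\cP-E$ by normalizing the measure
$|F_A|^2\,d\mathrm{vol}$ of the metric $g_b$. For an instanton, $m(A)$ is the
Chern-Weil form $\frac1{8\pi^2}\operatorname{tr}(F_A\wedge F_A)$.

\begin{proposition}
The map $m\colon\cM\to\cP-E$ is proper.
\label{prop:proper}
\end{proposition}

\begin{proof}
Work in a chart. Let $A_n$ be instantons over points $b_n\to b$, and suppose
that $m(A_n)$ converges to a measure $m_\infty$ which is not a point mass. The
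round energy density of $A_n$ is bounded by a fixed multiple of $m(A_n)$.
\smallskip

\noindent{\sl Step I.} $m_\infty$ has no atoms.
\smallskip

Given $x\in S^4$ and $\epsilon>0$, choose a small $r$ so that the closed ball
of radius $2r$ about $x$, with $x$ removed, has measure less than $\epsilon$.
Take $n$ large, and replace $A_n$ by a close smooth approximation. By
Fubini's theorem there is a sphere about $x$, of radius between $r$ and $2r$,
on which the curvature has squared $L^2$ norm $O(\epsilon)$ after rescaling to
the unit $3$-sphere. The Chern-Weil integral over the enclosed ball is
$m_\infty(\{x\})+O(\epsilon)$, and modulo $\Z$ it is the Chern-Simons
invariant of the boundary. This invariant tends to $0$ with $\epsilon$. For
by~\cite{U}, connections on $S^3$ whose curvature tends to $0$ in $L^2$
subconverge weakly in $W^{1,2}$, modulo gauge, to the trivial connection, and
the Chern-Simons functional is continuous under such convergence. So
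$m_\infty(\{x\})$ is an integer, and must be~$0$.
\smallskip

\noindent{\sl Step II.} The curvatures are bounded in $L^p$.
\smallskip

By step~I, we can cover $S^4$ by finitely many balls on which the energy of
$A_n$ is as small as we please for all large $n$. On each ball,
Uhlenbeck's theorem~\cite{U} provides a connection form $a\in W^{1,p}$ with
$d^*a=0$ and $\|a\|_4\leq c\|F\|_2$. For a cutoff function $\chi$ we have
$P^+d(\chi a)=P^+(d\chi\wedge a-\chi a\wedge a)$. So (\ref{eq:DS}), the
elliptic estimate for $d+d^*$, and the H\"older and Sobolev inequalities give
$$\|\nabla(\chi a)\|_p\leq c'\|a\|_4\|\nabla(\chi a)\|_p+c_\chi\|a\|_4\ ,$$
where $c$ and $c'$ do not depend on the ball. We absorb the first term on the
right, and obtain the bound.
\smallskip

\noindent{\sl Step III.} A subsequence converges.
\smallskip

By~\cite{U}, after gauge transformations a subsequence converges weakly in
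$W^{1,p}$, hence strongly in $L^q$. Adding a fixed smooth connection $A'$ on a
complementary bundle, write $d_{A_n}\oplus d_{A'}=d+\alpha_n$. Then
$$P^+d\alpha_n=P^+(F_{A'}-\alpha_n\wedge\alpha_n)$$
converges in $L^p$. By (\ref{eq:DS}), so does $d\alpha_n$. Thus the $A_n$
converge in $\cA$. Since $G$ is compact, the original sequence subconverges
in $\cM$.
\end{proof}

\subsection{A finite-dimensional model}
\label{sec:model}

In this section and the next, $B$ is a compact simply-connected PL
submanifold of codimension $0$ in a Euclidean space. Instead of perturbing
the equations, we thicken the moduli space in the manner of Kuranishi
(see~\cite{Ko} for such constructions in smooth families). By a
\emph{fiberwise smooth} manifold over the interior of $B$ we mean a manifold
with local product coordinates whose transition maps are smooth along the
fibers, with all fiber derivatives continuous in $b$.

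\begin{lemma}
Let $C\subset\cM$ be a compact $G$-invariant set lying over the interior of
$B$. There are a representation $\fo=\fg^r$ and an oriented fiberwise smooth
$G$-manifold $\cN\subset\cB\times\fo$ with the following properties.
\begin{enumerate}
\item[(a)] The zero set of the projection $s\colon\cN\to\fo$ is an open
neighborhood of $C$ in $\cM$.
\item[(b)] Each stabilizer is the center of $G$ or is conjugate to $\Gamma$.
At its fixed points, $\Gamma$ acts on the tangent space with weights $0$
and~$\pm3$ only.
\item[(c)] Along $C$, the vertical tangent bundle satisfies
$T\cN=\ind D_A^++\fo+\fg$, where $D_A^+$ is coupled to the adjoint bundle.
\end{enumerate}
\label{lem:model}
\end{lemma}

\begin{proof}
Let $A\in C$. The cokernel of $P^+d_A$ on the adjoint bundle is a
finite-dimensional representation of $\Gamma_A$. The center acts trivially,
and if $\Gamma_A$ is a circle, its weights are $0$ and $\pm3$. So there is a
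$\Gamma_A$-equivariant linear map from a sum of copies of $\fg$ to
$\Omega^+(\ad)$ that maps onto the cokernel. Using a chart, extend it as a
constant map over the slice through $A$ and over nearby points of $B$.

We next cut this map off. For small $\epsilon$, and $b$ in a small compact
neighborhood, the instantons $A+a$ in the slice with $\|a\|=\epsilon$ form a
compact set, by step~III above. So $\|a\|_{L^2}$ has a positive lower bound on
them. Multiply our map by a cutoff function of $b$, and by a smooth function
of $\|a\|_{L^2}^2$ that equals $1$ at $0$ and vanishes near these instantons.
Extend it by gauge equivariance, with $\cG$ acting on $\fg$ by evaluation at
$z$, and extend by zero outside the tube $\|a\|<\epsilon$. The discontinuities
lie in a closed set disjoint from $\cM$, which we delete. Adding finitely many
such maps, we obtain equivariant linear maps
$\sigma_A\colon\fo\to\Omega^+(\ad)$, defined for $A$ near $\cM$, for which
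$P^+d_A+\sigma_A$ is surjective along $C$.

Consider the equation
$$P^+F_A+\sigma_A(v)=0\ .$$
In slice coordinates its left side is smooth in $(a,v)$, and its derivatives
of every order are jointly continuous in $b$, $a$, $v$, and the directions of
differentiation. This is because a change of coordinates is a family of
affine maps followed by a smooth projection to a slice. In particular, the
second derivatives are locally uniformly bounded. The linearizations at the
center of the slice form a Fredholm family in $b$, by
proposition~\ref{prop:half}. So lemma~\ref{lem:inverse} supplies the uniform
inverses needed for the implicit function theorem with the parameter $b$. It
identifies the solutions near the orbit of $(A,0)$, for $A\in C$, with an open
subset of $G\times_{\Gamma_A}(B\times H)$, where $H$ is the kernel of the
linearization. Let $\cN$ be the union of these open sets of solutions. It is
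fiberwise smooth, and satisfies (a) and~(b).

Along $C$ we have $T\cN=\ker(P^+d_A+\sigma_A)/d_A\Omega^0_z$, and $d_A$ is
injective on $\Omega_z^0$. Choose a continuous lift of $T\cN$ to the kernel,
and a continuous right inverse of $P^+d_A+\sigma_A$. Together with $d_A$, these
give a bijection
$$\Omega^0_z\oplus T\cN\oplus\Omega^+\longrightarrow\Omega^1\oplus\fo\ .$$
Compose it with $D_A^++\sigma_A$. Modulo compact families, the result is zero
on $T\cN$ and is triangular on the other summands, with diagonal entries the
inclusion $\Omega_z^0\subset\Omega^0$ and the identity of $\Omega^+$. Its index
is $T\cN-\fg$, which proves~(c).

The fibers of $\cB$ are simply connected, since
$\pi_0(\cG_0)=\pi_4(\SU(3))=0$. So $\cB$ is a simply-connected absolute
neighborhood retract, and $C\to\cB$ factors up to homotopy through a
simply-connected finite complex. The index in (c) is pulled back from this
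complex, so $T\cN$ is orientable along $C$. After shrinking $\cN$ to a smaller
invariant neighborhood of $C$, we may orient it.
\end{proof}

The proof of (c) applies equally to families twisted by a principal bundle
over a compact space. At fixed points of $\Gamma$, it applies to each weight
space separately.

\subsection{The reducible instantons}
\label{sec:reducibles}

The Chern character of an $\SU(2)$-bundle with second Chern class $c$ is
$$\varphi(c)=2\cos\sqrt c=2-c+\tfrac1{12}c^2-\cdots\ .$$
Let $u$ be a variable of degree $4$. By (\ref{eq:omega}),
$\varphi(u+\omega)=\varphi(u)+\psi(u,e)\,\omega$, where
$$\psi(u,e)=\frac{\varphi(u)-\varphi(u-e)}{e}=-1+\frac{2u-e}{12}-\cdots\ .$$
So for a bundle with second Chern class $u+\omega$, the right side of
(\ref{eq:index}) for $D_A^+$ is
\begin{equation}
w(u)=-\varphi(u)+x^+\,\psi(u,e)\ .
\label{eq:w}
\end{equation}
Let $w_i\in H^*(B)[u]$ be its component of degree $2i$. Note that $w_0=0$.

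\begin{proposition}
The ideal of $H^*(B)[u]$ generated by $w_1,\dots,w_{2j}$ contains no nonzero
element of $H^*(B)$.
\label{prop:ideal}
\end{proposition}

\begin{proof}
Let $C_0\subset B$ be the complement of an open collar of $\partial B$. We may
assume that the metric is round over an interior point $b_0$ of $C_0$. The
$\SU(2)$ instantons of charge $1$ on the round sphere, modulo gauge, form an
open $5$-ball, and are cut out transversely. The map $m$ extends to an
imbedding of the closed ball that is the identity from its boundary to the
fiber $E_{b_0}\subset\cP$ (see~\cite{A-H-S}, and section~3.4 of~\cite{D-K}).

Let $\tau\in H^5(\cP,E)=H^5_c(\cP-E)$ be the coboundary of $\omega$. Then
$m^*\tau$ has integral $\pm1$ over the $5$-ball. Choose a compact set
$C_1\subset\cP-E$ supporting $\tau$, and enlarge it so that its preimage in the
$5$-ball is a closed ball. Let $C$ be the set of $A\in\cM$ that lie over $C_0$
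and have $m(A)\in C_1$. By proposition~\ref{prop:proper} it is compact. Take
$\cN$ as in lemma~\ref{lem:model}.
\smallskip

\noindent{\sl Step I.} The link of the reducibles.
\smallskip

The normalizer of $\Gamma$ is generated by $\Gamma$ and the upper left
$\SU(2)$, which acts on the fixed set $\cN^\Gamma$ with stabilizers
$\{\pm1\}$. So the singular locus of $\cN/G$ is the manifold
$\cR=\cN^\Gamma/\SU(2)$. Since $6$ is invertible in $\Bbbk$,
$$H^*_{\SU(2)\times\Gamma}(\cN^\Gamma)=H^*(\cR)[t]\ ,$$
where $t$ is the first Chern class of the character $\lambda$. We identify $u$
with the image of $c_2\in H^4(B\SU(2))$.

Let $\nu$ be the normal bundle of $G\cdot\cN^\Gamma$ in $\cN$, restricted to
$\cN^\Gamma$. It is a complex $\SU(2)$-equivariant bundle on which $\Gamma$ acts
with weight $3$. If its rank is $k$, its equivariant Euler class is
$\eul(\nu)=\sum c_i(\nu)(3t)^{k-i}$. The exponential map of an invariant
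fiberwise metric provides an invariant tubular neighborhood of
$G\cdot\cN^\Gamma$. The complement of this neighborhood, divided by $G$, is an
oriented manifold whose boundary is the $\C\mathbb P^{k-1}$-bundle $\mathbb
P(\nu)/\SU(2)$ over $\cR$. A class $\alpha\in H^*_G(\cN,\cN-C)$ has compact
support on this manifold, so its integral over the boundary is $0$. The usual
formula for integration along a projective bundle now shows that, for a
suitable orientation of $\cR$,
\begin{equation}
\text{the coefficient of $t^{-1}$ in }\ \int_{\cR}\frac{\alpha}{\eul(\nu)}\
\text{ is zero.}
\label{eq:residue}
\end{equation}
\smallskip

\noindent{\sl Step II.} The classes $t$ and $u$ extend to $H^*_G(\cN)$.
\smallskip

The universal $G$-equivariant bundle of rank $3$ on $\cB\times_BE$ splits over
$\cN^\Gamma$ as $\E\oplus\LL$, where $\Gamma$ has weight $1$ on $\E$ and weight
$-2$ on $\LL$. Along $z$ this is the standard splitting $\C^2\oplus\C$. Classes
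of degree $2$ are detected along $z$. So on the Borel construction for
$\SU(2)$ alone, $\LL$ is trivial, $c_1(\E)=0$, and $c_2(\E)=u+\omega$. Taking
the weights into account, the total equivariant Chern class of the universal
bundle restricts to
$$(1+2t+t^2+u+\omega)(1-2t)\ .$$
Hence the globally defined classes $\pi_*c_3$ and $z^*c_2$ restrict to $-2t$
and $u-3t^2$. It follows that every element of $H^*(B)[u,t]$ extends.
\smallskip

\noindent{\sl Step III.} The normal bundle.
\smallskip

Write $\fo=\fo^\Gamma\oplus\fo'$ and $\fg=\fg^\Gamma\oplus\fg'$, where the second
summands are complex of weight $3$. The weight $3$ part of $T\cN$ is
$\nu\oplus\fg'$, and that of the adjoint bundle is
$\operatorname{Hom}(\LL,\E)\cong\E$. Let $Y=C^\Gamma\times_{\SU(2)}S^{4N-1}$,
for $N$ large. By lemma~\ref{lem:model}(c), $\nu-\fo'$ is the index over $Y$ of
$D_A^+$ coupled to $\E$. By proposition~\ref{prop:half},
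\begin{equation}
\ch(\nu-\fo')=w(u)
\label{eq:normal}
\end{equation}
on $C^\Gamma/\SU(2)$, and therefore on a neighborhood of this set in $\cR$. In
particular $\nu$ and $\fo'$ have the same rank there, so that
$$\frac{\eul(\fo')}{\eul(\nu)}=\sum_{i\geq0}c_i(\fo'-\nu)\,(3t)^{-i}\ .$$
\smallskip

\noindent{\sl Step IV.} Conclusion.
\smallskip

Let $\theta$ and $\theta_0$ be the pullbacks under $s$ of the equivariant Thom
classes of $\fo$ and $\fo^\Gamma$. On $\cN^\Gamma$ we have
$\theta=\theta_0\eul(\fo')$. Fix $\beta\in H^*(B,\partial B)=H^*(B,B-C_0)$. The
product $\theta\cdot m^*\tau\cdot\beta$ is supported on $C$. For $f\in
H^*(B)[u]$, put
$$I_\beta(f)=\int_{\cR}\theta_0\cdot m^*\tau\cdot\beta\cdot f\ .$$
By step~II, for each $i\geq1$ we may apply (\ref{eq:residue}) to the product of
$\theta\cdot m^*\tau\cdot\beta$ with an extension of $f\,t^{i-1}$. This gives
$$\int_{\cR}\theta_0\cdot m^*\tau\cdot\beta\cdot f\cdot c_i(\fo'-\nu)=0\ .$$
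By (\ref{eq:normal}) and Newton's identities, near the support of the
integrand the classes $c_i(\fo'-\nu)$ with $1\leq i\leq2j$ are given by
polynomials in $w_1,\dots,w_{2j}$, and these polynomials generate the same
ideal as $w_1,\dots,w_{2j}$. So $I_\beta$ vanishes on this ideal.

Suppose now that $f\in H^*(B)$ is homogeneous and nonzero. By Poincar\'e
duality we can choose $\beta$ so that $\beta f$ is dual to the point $b_0$.
Then $I_\beta(f)$ is the integral of $\theta_0\cdot m^*\tau$ over the fiber of
$\cR$ above $b_0$. On that fiber, $s$ is transverse to $0\in\fo^\Gamma$, because
the round $\SU(2)$ instantons are cut out transversely and $H^2(S^4)=0$. Its
zero set is an open subset of the $5$-ball, containing a closed ball that
supports $m^*\tau$. So $I_\beta(f)=\pm1$, and $f$ does not lie in the ideal.
\end{proof}

\subsection{Calculation of the Pontryagin classes}
\label{sec:calculation}

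\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $B$ be as in section~\ref{sec:model}, and write $x^+=-2+x_1+x_2+\cdots$
with $x_i\in H^{2i}(B)$. From (\ref{eq:w}),
$$w_2=\tfrac23u+\tfrac16e-x_2\ .$$
So the ideal of proposition~\ref{prop:ideal} contains $u-u_0$, where
$u_0=\frac32x_2-\frac14e\in H^4(B)$. It therefore contains the classes
$w_i(u_0)\in H^*(B)$ for $i\leq 2j$, and these must vanish. That is,
\begin{equation}
x^+=\varphi(u_0)/\psi(u_0,e)\ .
\label{eq:solution}
\end{equation}
Thus each component of $x^+$ is a universal polynomial in the two classes
$x_2$ and $e$ of degree $4$. Suppose that $E$ also carries an $\SU(2)$-bundle
$V'$, trivialized along $z$, with $c_2=-1$ on the fibers. Reversing the
orientation of the fibers replaces $x^+$ by $-x^-$, so we obtain the
corresponding formula for $x^-$.

We now pass to the universal case. The pairs $(V,V')$ on the fibers of the
universal sphere bundle are classified by a fibration over $\BSPL(4)$ whose
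fiber is a product of two components of $\Omega^4B\SU(2)\simeq\Omega^3S^3$. Let
$X$ be the universal cover of its total space. The fiber of $X\to\BSPL(4)$ is
connected and has finite homotopy groups, so this map is an isomorphism on
$\Bbbk$-cohomology through degree $4j$. Since the $x^\pm$ are natural and
$\Bbbk$ is a field, they define classes in $H^*(X)$. A map from a finite
complex to $X$ factors through a simply-connected finite complex, which we
may replace by a regular neighborhood in Euclidean space. So
(\ref{eq:solution}) and its counterpart for $x^-$ hold in $H^*(X)$.

By proposition~\ref{prop:half}, $4\widehat L=x^--x^+$. Consequently
$L_1,\dots,L_j$, and with them $p_1,\dots,p_j$, lie in the subring of
$H^*(\BSPL(4))$ generated by $H^4$. Since $\PL(4)/\Or(4)$ is $3$-connected
\cite{H-W,H-M}, $H^4(\BSPL(4))$ injects into $H^4(\BSO(4))$, and so is spanned
by $e$ and $p_1$. Thus $p_2,\dots,p_j$ are polynomials in $e$ and $p_1$.
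Restriction to $H^*(\BSO(4))=\Bbbk[e,p_1]$ identifies these polynomials as
$e^2,0,\dots,0$.
\end{proof}

As a check, suppose that $\xi$ is a sum of complex line bundles with Chern
classes $a$ and $b$, so that $e=ab$. Then $u_0=-(a-b)^2/4$, and
(\ref{eq:solution}) reads $x^+=-2\cosh(\frac{a-b}2)\,\widehat A(\xi)$. Likewise
$x^-=2\cosh(\frac{a+b}2)\,\widehat A(\xi)$. Their difference is
$4\cosh(\frac a2)\cosh(\frac b2)\,\widehat A(\xi)=4\widehat L(\xi)$, as it should
be.

\section{Topological bundles}
\label{sec:topological}

In this section we compare theorem~\ref{thm:main} with what is known for
topological bundles. By Essay~V of~\cite{K-S}, $\Top/\PL$ is a $K(\Z/2,3)$,
and so is $\Top(n)/\PL(n)$ for each $n\geq5$. In particular, the classes $p_i$
and $L_i$ are defined for topological bundles with the same coefficients as
before. We will use the following result, which is the rank $4$ case of
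Proposition~2.2 of~\cite{G-RW}. Here $C_\ell$ is the cyclic group of order
$\ell$.

\begin{theorem}[Galatius and Randal-Williams]
Let $\ell$ be an odd prime, and let classes $y_i\in H^{4i}(BC_\ell;\F_\ell)$ be
given for $1\leq i\leq(\ell-3)/2$. Then there is an oriented topological
$\R^4$-bundle over $BC_\ell$ with $e\neq0$ and $L_i=y_i$ in
$H^*(BC_\ell;\F_\ell)$.
\label{thm:GRW}
\end{theorem}

\noindent After a trivial line bundle is added, these bundles admit PL
structures, since $H^4(BC_\ell;\Z/2)=0$. This accounts for the failures modulo
$\ell$ in table~\ref{tab:relations}, and shows that the relations ($*$) for
$\PL(n)$ each hold modulo almost every prime if and only if $n\leq4$.

\begin{theorem}
The groups $\PL(4)$ and $\Top(4)$ differ at almost every prime, in the
following sense.
\begin{enumerate}
\item[(a)] For every sufficiently large prime $\ell$, the homomorphism
$$H^8(\BSTop(4);\F_\ell)\longrightarrow H^8(\BSPL(4);\F_\ell)$$
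is not injective, and there is a topological $\R^4$-bundle $\zeta$ over a lens
space $S^9/C_\ell$ which has no PL structure, although $\zeta\oplus\R$ has one.
\item[(b)] The group $\pi_i(\Top(4)/\PL(4))$ is infinite for some $i\leq7$.
\end{enumerate}
\label{thm:top}
\end{theorem}

\begin{proof}
Apply theorem~\ref{thm:GRW} with $y_1=y_2=0$, and let $\zeta$ be the restriction
of the resulting bundle to $S^9/C_\ell\subset BC_\ell$. For large $\ell$ we have
$p_1(\zeta)=p_2(\zeta)=0$. But $e(\zeta)^2\neq0$, since the even cohomology of
the lens space agrees through degree $8$ with a polynomial ring on one
generator. So $p_2-e^2$ is nonzero on $\zeta$, while by theorem~\ref{thm:main}
it vanishes on $\BSPL(4)$. This proves~(a).

If the groups in (b) were all finite, then for large $\ell$ the fiber of
$\BSPL(4)\to\BSTop(4)$ would have no reduced $\F_\ell$-cohomology through
degree~$7$. The Serre spectral sequence would then contradict~(a).
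\end{proof}

\section{Diffeomorphism groups}
\label{sec:diffeomorphisms}

We conclude by returning to the Smale Conjecture. Recall that
$\Diff(S^n)\simeq\Or(n+1)\times\Diff_\partial(D^n)$. The PL form of Morlet's
theorem~\cite{B-L}, which is valid for $n=4$, gives
$$\pi_{k-5}(\Diff_\partial(D^4))\cong\pi_k(\PL(4)/\Or(4))$$
for $k\geq5$. The homotopy groups of $\Or(4)$ are finite above degree $3$, so
for $j\geq2$ we have
$$\pi_{4j-6}(\Diff_\partial(D^4))\otimes\Q\cong\pi_{4j}(\BSPL(4))\otimes\Q\ .$$
Evaluation of $p_j$ on this group is the $j$th \emph{Pontryagin-Weiss class}.
For disks of any dimension $n\geq6$, the corresponding classes are nonzero
for all $j>n/2$ \cite{K-K}.

An element of $\pi_{k-5}(\Diff_\partial(D^4))$ can also be assembled into a
single diffeomorphism of $D^{k-1}$, and hence determines an element of the
group $\Theta_k$ of homotopy $k$-spheres. This is the \emph{Gromoll map}. Under
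Morlet's isomorphism it becomes the stabilization
$\pi_k(\PL(4)/\Or(4))\to\pi_k(\PL/\Or)=\Theta_k$ (see~\cite{B-L,C-S-S}). The
analogous map for $D^3$ is zero, by Hatcher's theorem, and the one for $D^6$
is nonzero for infinitely many $k$ \cite{C-S-S}. Weiss~\cite{W1} found a
restriction at the prime $2$ on the images of such maps, which excludes the
Milnor sphere. For $D^4$, we obtain restrictions at odd primes.

\begin{theorem}
Let $j\geq2$.
\begin{enumerate}
\item[(a)] The Pontryagin-Weiss class vanishes on
$\pi_{4j-6}(\Diff_\partial(D^4))$. Equivalently, the image of
$\pi_{4j-1}(\PL(4))\to\pi_{4j-1}(\PL)$ is finite.
\item[(b)] The order of the image of the Gromoll map
$\pi_{4j-6}(\Diff_\partial(D^4))\to\Theta_{4j-1}$ is not divisible by any prime
$\ell>2j+1$.
\item[(c)] There is an exotic $(4j-1)$-sphere of odd prime order, bounding a
parallelizable manifold, which does not lie in this image.
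\end{enumerate}
\label{thm:diff}
\end{theorem}

\begin{proof}
Since $e^2$ vanishes on spheres, theorem~\ref{thm:main} shows that $p_j$
vanishes on $\pi_{4j}(\BSPL(4))$. The group $\pi_{4j}(\BSPL)$ is finitely
generated, and is detected by $p_j$ modulo torsion. This proves~(a).

For (b), let $x\in\pi_{4j-1}(\PL(4)/\Or(4))$. The group
$\pi_{4j-2}(\Or(4))\cong\pi_{4j-2}(S^3\times S^3)$ is finite, and by Serre's
theorem it has no $\ell$-torsion, since $4j-2<2\ell$. So a multiple of $x$ by
an integer prime to $\ell$ lifts to $\pi_{4j-1}(\PL(4))$. By (a), the lift maps
to a torsion element of $\pi_{4j-1}(\PL)$. There is an exact sequence
$$0\longrightarrow\Z\longrightarrow\pi_{4j-1}(\PL)\longrightarrow
\pi^s_{4j-1}\ ,$$
in which $\Z$ is $\pi_{4j}(\mathrm G/\PL)$ \cite{M-M}. So the torsion subgroup
injects into the stable stem $\pi^s_{4j-1}$, which has no $\ell$-torsion since
$4j-1<2\ell-3$. Therefore the image of $x$ in $\Theta_{4j-1}$ has order prime
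to~$\ell$.

For (c), recall from~\cite{K-M} that the subgroup $bP_{4j}$ of $\Theta_{4j-1}$
has order divisible by $2^{2j-1}-1$. By Bang's theorem on primitive divisors,
this number has a prime factor $\ell$ modulo which $2$ has order $2j-1$. Then
$\ell$ is odd and $\ell\equiv1\bmod{(2j-1)}$, so $\ell\geq4j-1>2j+1$. By (b), no
element of order $\ell$ in $bP_{4j}$ lies in the image.
\end{proof}

For example, no exotic sphere of order $7$ in dimension $7$, of order $31$ in
dimension $11$, or of order $127$ in dimension $15$ arises from a family of
diffeomorphisms of the $4$-disk.

\end{document}
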